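\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathfrak V}

\begin{document}

\title[On bounded Engel elements]{On bounded Engel elements, normal Engel subgroups and groups of prime exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that there is a number $n$ such that, for every large prime $p$, some group of exponent $p$ has a right $n$-Engel element which is not a left Engel element. Hence the bounded right Engel elements of a group need not form a subgroup. This answers two questions from Abdollahi's survey of Engel elements.

The same group is a product of two normal $n$-Engel subgroups, although it is not an Engel group. We also obtain torsion-free examples, and finitely generated infinite simple $n$-Engel groups of exponent $p$.
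\end{abstract}

\maketitle

\section{Introduction}

Write $[g,x]=g^{-1}x^{-1}gx$, $[g,_{1}x]=[g,x]$ and $[g,_{k+1}x]=[[g,_{k}x],x]$. An element $a$ of a group $G$ is \emph{right Engel} if for every $x\in G$ there is $k$ with $[a,_{k}x]=1$, and \emph{left Engel} if for every $x$ there is $k$ with $[x,_{k}a]=1$. These elements form sets $R(G)$ and $L(G)$. If one value $k=n$ serves for all $x$, then $a$ is right or left \emph{$n$-Engel}. Such \emph{bounded} Engel elements form sets $\overline R(G)$ and $\overline L(G)$.

All four sets are subgroups when $G$ is noetherian \cite{baer} or soluble \cite{gruenberg}. Bludov showed that $L(G)$ need not be a subgroup \cite{bludov}, and Sozutov did the same for $\overline L(G)$ \cite{sozutov}. For fixed $n$, the right $n$-Engel elements need not form a subgroup \cite{ak} and need not be left $n$-Engel \cite{macdonald}. Those examples are nilpotent, so only the value of $n$ is at stake in them. Heineken proved that $R(G)^{-1}\subseteq L(G)$ and $\overline R(G)^{-1}\subseteq\overline L(G)$ \cite{heineken}. The following questions are listed in \cite[Sections 1 and 2]{ab}: \emph{Is $\overline R(G)$ a subgroup? Is it true that $\overline R(G)\subseteq L(G)$ in every group?} Our main result answers both in the negative.

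\begin{theorem}\label{main}
There is a natural number $n$ such that, for every sufficiently large prime $p$, there is a group $G=\gp{a,b,g}$ of exponent $p$ with the following properties.
\begin{itemize}
\item[1.] $[a,_{n}x]=1$ for every $x\in G$.
\item[2.] $[g,_{k}a]\neq1$ for every $k$, and all nilpotent quotients of $\gp{a,g}$ are cyclic.
\item[3.] Every element which is not conjugate to $a$ is left $n$-Engel.
\item[4.] There is a homomorphism $\varepsilon:G\to(\Z/p)^2$ with $\varepsilon(a)=(1,0)$ and $\varepsilon(b)=(0,1)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{sets}
There is a group $G$ such that $\overline R(G)\not\subseteq L(G)$ and neither $\overline R(G)$ nor $\overline L(G)$ is a subgroup. It can be taken to have any sufficiently large prime exponent, or to be torsion-free.
\end{corollary}

Another old question, recalled in \cite{dolbak}, is whether a product of normal Engel subgroups is an Engel group. It fails even when the factors are $n$-Engel.

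\begin{corollary}\label{product}
There is a group which is a product of two normal $n$-Engel subgroups and is not an Engel group. It can be taken to have any sufficiently large prime exponent, or to be torsion-free.
\end{corollary}

Recall that $n$-Engel groups are locally nilpotent if $n\leq4$ \cite{hvl} or if they are residually finite \cite{wilson}. The general case is recorded as open in \cite{delbee}. Juh\'asz and Rips have described in lectures a small cancellation approach to a negative answer; we know of no published proof, and do not use that work. We obtain examples of prime exponent.

\begin{corollary}\label{simple}
For every sufficiently large prime $p$ there is a finitely generated infinite simple $n$-Engel group of exponent $p$, with $n$ independent of $p$.
\end{corollary}

Our starting point is Smoktunowicz's construction of a nil algebra whose adjoint group is not Engel \cite{smok}. She replaces Engel commutators by the recursion $z\mapsto zxz^{-1}$, whose words double in length and fold at their midpoints. The folds show that these words do not run along the relations which are imposed on each scale. We use the same recursion and the same folds in a hyperbolic group. There the folds show that two Engel sequences run along each other only if they are essentially equal. This lets us terminate all Engel sequences of a given scale at once. One sequence is periodic, so it does not grow and it survives. Periodic sequences were used to disprove the Engel property in \cite{bartholdi}.

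We pass from one scale to the next by the method of Delzant and Gromov \cite{dg}, in the form given by Coulon \cite{c1,c2}. Lemma \ref{margulis} and the treatment of the parameters $A$ and $\lambda$ follow those papers. Controlling finite subgroups through model groups is an idea from the Burnside problem for even exponents; see \cite{c2}. Several constants come from compactness arguments, so we obtain no explicit value of $n$.

Section \ref{notation} fixes notation and deduces the corollaries. Sections \ref{finite} and \ref{pairs} study Engel sequences in hyperbolic groups. Section \ref{base} constructs the initial group, and Section \ref{trees} proves the rigidity statement described above. Sections \ref{adding} and \ref{quotient} contain the inductive step and the proof of Theorem \ref{main}.

\section{Notation and applications}\label{notation}

\noindent{\bf Proof of Corollaries \ref{sets} and \ref{product}.}
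Let $G$ be as in Theorem \ref{main}. Then $a\in\overline R(G)\setminus L(G)$, so Heineken's theorem gives $a^{-1}\in\overline L(G)\setminus R(G)$. The preimages under $\varepsilon$ of $\gp{(0,1)}$ and $\gp{(1,1)}$ are normal subgroups with product $G$. They contain no conjugate of $a$, so they are $n$-Engel. As $n$ is independent of $p$, these properties pass to a nonprincipal ultraproduct over the primes, and this ultraproduct is torsion-free. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{simple}.}
Let $H=\gp{a,g}$. The group $H/H''$ is a finite $p$-group, so it is cyclic. Hence $H'$ is perfect, nontrivial and finitely generated. It lies in $\ker\varepsilon$, so it is $n$-Engel. Any simple quotient of $H'$ is as required. \qed

\medskip
For a pair $(u,x)$ of elements of a group we put, following \cite{smok},
\[u_0=u,\qquad u_{k+1}=u_kxu_k^{-1}.\]
Thus $u_k$ is a word of length $2^{k+1}-1$ in which $u^{\pm1}$ and $x^{\pm1}$ alternate. We write $f^h=h^{-1}fh$.

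\begin{lemma}\label{algebra}
\begin{itemize}
\item[1.] If $u=g^{-1}$ and $k\geq1$, then $[g,_{k}x]=1$ if and only if $u_k=x$.
\item[2.] $u_kx^{-1}\in\gamma_{k+1}(\gp{u,x})$.
\item[3.] In a group of class at most $c$, the element $h$ normalises $\gp{f^{h^i}:0\leq i<c}$.
\item[4.] Let $p\neq3$. In a residually (finite $p$)-group, for given $t,t'$ there is at most one $\gamma$ with $\gamma t\gamma^2t'=1$.
\end{itemize}
\end{lemma}
\begin{proof}
By induction, $[g,_{k}x]^{-1}=x^{-k}u_kx^{k-1}$. If $w=u_kx^{-1}$, then $u_{k+1}x^{-1}=wxw^{-1}x^{-1}$. The subgroup in 3 is generated by $f$ and the $[f,_{i}h]$ with $i<c$. For 4, use induction on the order of a finite $p$-group: two solutions differ by a central element, whose cube is then trivial.
\end{proof}

Fix $\delta\geq1$ which exceeds the absolute constant $\delta_1$ of Theorem \ref{sc} and is a hyperbolicity constant for all CAT$(-1)$ spaces. By an \emph{action} $(G,X)$ we mean a proper cocompact isometric action of a group without involutions on a proper geodesic $\delta$-hyperbolic space. Constants implied by $O(\cdot)$ are absolute. We write $\ell(g)$ for stable translation length, and for finite $S\subseteq G$ we put
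\[\|S\|=\min_{y\in X}\max_{s\in S}d(y,sy).\]
\emph{Elementary} means virtually cyclic. An element $t$ of infinite order lies in a unique maximal elementary subgroup $E(t)$. It has the form $F\rtimes\Z$ with $F$ finite, and $t^w\in E(t)$ implies $w\in E(t)$. An \emph{axis} of $t$ is a geodesic joining its fixed points at infinity. We use the following standard facts \cite{bh,c1}.

\begin{itemize}
\item A finite subgroup moves some point by $O(1)$. An element $g$ moves the midpoint of $[y,gy]$ by at most $\ell(g)+O(1)$. The same bound holds on an axis of $t$ if $g\in E(t)$.
\item If $g$ moves both ends of a geodesic by at most $\tau$, it moves all its points by at most $\tau+O(1)$. Further than $\tau+O(1)$ from the ends, $g$ agrees up to $O(1)$ with a translation along the geodesic.
\item If $g$ has infinite order and axis $L$, then
\begin{equation}\label{axis}
d(y,gy)=\ell(g)+2d(y,L)+O(1+1/\ell(g)).
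\end{equation}
This is standard for $\ell(g)\geq100\delta$. Otherwise apply that case to $g^{\lceil100\delta/\ell(g)\rceil}$ at the midpoint of $[y,gy]$.
\end{itemize}

Given actions $(G_i,X_i)$, base points and scales $\mu_i\to\infty$, the ultralimit of the spaces $X_i/\mu_i$ is a real tree, which we call the \emph{limit tree} (compare \cite{paulin}). The elements of the ultraproduct of the $G_i$ which move the base points by a bounded multiple of $\mu_i$ act on it. Their translation lengths are the limits of the rescaled stable lengths. If $\mu_i=\|S_i\|$ and the base points realise this minimum, then $(S_i)$ has no common fixed point. ``Almost all'' refers to the ultrafilter. The \emph{characteristic set} of an isometry of a tree is its fixed set or its axis.

We say that $(u,x)$ \emph{expands} if $\|u_k,x\|\geq2^k$ for all $k\geq0$. In this case every $(u_k,x)$ expands.

\begin{lemma}\label{pingpong}
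If $u$ and $x$ have disjoint characteristic sets in a limit tree, then $(u,x)$ expands in almost all the actions.
\end{lemma}
\begin{proof}
Let $o$ be the midpoint of the bridge between the two sets. Both elements move $o$, and the Gromov products $(u^{\pm1}o\cdot x^{\pm1}o)_o$ vanish. By the local-to-global principle, in almost all the actions every alternating word of length $N$ moves $o$ by at least $N$. The powers of $u_kx^{-1}$ are alternating, so $\ell(u_kx^{-1})\geq2^{k+1}$.
\end{proof}

\section{Finite subgroups}\label{finite}

Let $c\geq10$, let $p>c$ be a prime, and let $\V$ be the variety of groups of exponent dividing $p$ and class at most $c$. Let $d_0$ be a sufficiently large absolute constant, and let $A>0$. An action satisfies {\bf Assumption 1} if the following hold.
\begin{itemize}
\item[1.] For all finite subgroups $F\leq V$ of $G$ there are $M\in\V$ and a homomorphism $\varphi:V\to M$, injective on $F$, with this property. If $F'\leq V$ contains a conjugate of $F$, and $w\in G$ satisfies $F'^{w}\leq V$, then there is $w'\in M$ with $\varphi(s^w)=\varphi(s)^{w'}$ for all $s\in F'$.
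\item[2.] If a finite set $S$ moves every point of a geodesic of length $A$ by at most $d_0$, then $\gp S$ is elementary.
\end{itemize}
Taking $V=F$ we see that every finite subgroup $F$ is in $\V$. Moreover,
\begin{equation}\label{aut}
F\rtimes\bigl(N_G(F)/C_G(F)\bigr)\in\V,
\end{equation}
since this group is a section of $M\rtimes M\cong M\times M$.

\begin{lemma}\label{margulis}
Let Assumption 1 hold. If a finite set $S$ moves $y$ and $y'$ by at most $\tau$, and $d(y,y')\geq10c(\tau+d_0)+A$, then $\gp S$ is elementary.
\end{lemma}
\begin{proof}
Away from its ends, $[y,y']$ is translated by the elements of $S$ up to $O(1)$, and those of finite order move it by $O(1)$. So we may assume that some $h\in S$ has infinite order. Let $g\in S$ and $f_i=[g,h]^{h^i}$. The elements $f_0,\dots,f_{c+1}$ move a middle segment of length $A$ by $O(1)$, so they generate an elementary group $V$.

If $V$ is infinite, then $f_0$ has infinite order and $h\in E(f_0)$. If $V$ is finite, apply Assumption 1 to $F=F'=\gp{f_0,\dots,f_c}$ and $w=h$. Lemma \ref{algebra} gives $f_c\in\gp{f_0,\dots,f_{c-1}}$, so $h$ normalises this finite group. In both cases $f_0\in E(h)$. Hence $h^g\in E(h)$ and $g\in E(h)$.
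\end{proof}

\section{Pairs with large displacement}\label{pairs}

The relation $\gamma t\gamma^2t'=1$ will turn out to be the obstruction to the growth of an Engel sequence. We first show that its solutions are short.

\begin{lemma}\label{three}
Let $\gamma,t,t'$ be isometries of a real tree with $\gamma t\gamma^2t'=1$. Let $Y$ be a closed subtree invariant under $t$ and $t'$. If $Y\cap\gamma Y$ has at most one point, then $\gamma,t,t'$ have a common fixed point.
\end{lemma}
\begin{proof}
Put $Y_i=\gamma^iY$ and $\eta=\gamma^2t'=t^{-1}\gamma^{-1}$. Then $\gp{\gamma,t,t'}=\gp{\gamma,\eta}$ and
\begin{equation}\label{cyc}
\gamma(Y_0,Y_1)=(Y_1,Y_2),\qquad \eta(Y_0,Y_1)=(Y_2,Y_0).
\end{equation}
If the three subtrees meet pairwise, the three points of intersection coincide, and this point is fixed. Otherwise they are pairwise at the same distance $r>0$. Any two have the same projection to the third, as otherwise their distance would exceed $2r$. So the three bridges have a common midpoint, which is fixed.
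\end{proof}

\begin{lemma}\label{short}
In any action, let $t$ have infinite order, $t'\in E(t)$, $\gamma\notin E(t)$ and $\gamma t\gamma^2t'=1$. Then $\|\gamma,t,t'\|=O(1)$.
\end{lemma}
\begin{proof}
Otherwise there is a limit tree in which $\gamma,t,t'$ have no common fixed point. If $t,t'$ are elliptic, then so is $tt'$, because translation lengths in $E(t)$ are subadditive. They then fix a common point, contrary to Lemma \ref{three}. So the axes converge to a line $Y$ translated by $t$ and $t'$. Keep the notation of (\ref{cyc}). By Lemma \ref{three}, the three arcs $Y_i\cap Y_j$ are nondegenerate. Let $J\neq\emptyset$ be their intersection.

Suppose that $J$ is not a point. Then in almost all the actions the three axes have a long common part, and their pairwise overlaps have the same finite length up to $O(1)$. Approximate these three geodesics by a tree with error $O(1)$. At each end of the common part at most one pair stays together. So one of the overlaps, and hence each of them, is the common part up to $O(1)$. Its midpoint is moved by $O(1)$ by $\gamma$ and $\eta$, a contradiction.

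So $J=\{o\}$, and the three arcs leave $o$ in different directions. Orient $Y_i$ by transport from $Y$; the maps (\ref{cyc}) preserve these orientations. Each line enters $o$ along one arc and leaves along another. If the two orientations agreed on one arc, they would agree on all, and the number of entrances would be even. As it is three, they are opposite on every arc. Hence $Y_0$ enters along $Y_0\cap Y_1$ if and only if $Y_1$ enters along $Y_1\cap Y_2$, and if and only if $Y_2$ enters along $Y_2\cap Y_0$. So $\gamma$ and $\eta$ fix $o$, a contradiction.
\end{proof}

Let $\Lambda_0$ be a sufficiently large absolute constant. An action satisfies {\bf Assumption 2} if the following holds. Let $h\in G$, $o\in X$ and $r=d(o,ho)\geq\Lambda_0$. Let $\Sigma$ be the set of elements moving both $o$ and $ho$ by at most $10^{-4}r$, and suppose that $h^2\in\Sigma$. Then:
\begin{itemize}
\item[1.] $\gp{h,\Sigma}$ is finite.
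\item[2.] If $d(o,\gamma o)\leq10^{-4}r$ and $\gamma h^2\gamma^2\in\Sigma$, then $\gp{h,\gamma}$ is finite.
\end{itemize}

\begin{proposition}\label{growth}
There are an absolute constant $\Lambda$ and a number $n_1=n_1(c,A)$ with the following property. Let Assumptions 1 and 2 hold, let $\gp{u,x}$ be nonelementary, and let $\|u,x\|>\Lambda$. If $u$ and $x$ have finite order, then $(u,x)$ expands. If $u$ is conjugate to $x$, then $(u_{n_1},x)$ expands.
\end{proposition}
\begin{proof}
If $\ell(u)=\ell(x)$ stays bounded while $\|u,x\|\to\infty$, then $u$ and $x$ have disjoint fixed sets in the limit tree, and Lemma \ref{pingpong} applies. So it suffices to treat the case where $\ell=\ell(x)$ exceeds a large absolute constant.

No $u_k$ lies in $E(x)$. Let $L$ be an axis of $x$, and let $s_k$ be the diameter of the projection to $L$ of the axis $u_kL$ of $u_{k+1}$. Lemma \ref{margulis} bounds $s_0/\ell$ in terms of $c$ and $A$. If $s_k\geq3\ell/2$, then $s_{k+1}=s_k-\ell+O(1)$, since $u_{k+1}$ shifts the overlap along $u_kL$ by $\ell+O(1)$. So $s_k\leq3\ell/2$ for some $k$ bounded in terms of $c$ and $A$. Renumber so that $k=0$. We claim that $(u_4,x)$ expands.

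If not, take counterexamples with $\ell\to\infty$ and their limit tree at scale $\|u_1,x\|$. By Lemma \ref{pingpong}, the characteristic sets of $u_1,\dots,u_4$ meet that of $x$. In particular $x$ is hyperbolic. Normalise its translation length to $1$, and let $L$ and $s_k$ now refer to the tree.

Let $v$ have translation length $1$, and let its axis meet $L$ in a segment $I$ of length $s$. If $s<1$, then $L\cap vL=\emptyset$. If $s>1$, then $L\cap vL=I\cap vI$ has length $s-1$. If $s=1$, identify $L$ with $\mathbb R$ so that $I=[-1,0]$ and $v(-1)=0$, and let $z\in\{x,x^{-1}\}$ act as $+1$. The axis of $v$ leaves $L$ at both ends of $I$. So if $L\cap vL$ has length $s'$, it is the interval from $0$ to $s'$, and
\begin{equation}\label{fold}
vz^{-1}(-r)=r\qquad(0\leq r\leq s').
\end{equation}

It follows that $s_0,s_1,s_2\geq1$. Hence $s_0=1$, and either $s_1=1$ or $s_1\geq2$. Apply (\ref{fold}) to $v=u_1$. The element $h=u_1z^{-2}$ reverses $\sigma=[0,1]$. If $s_1\geq2$, then $hz^{-1}$ reverses $[0,2]$, so its square fixes $\sigma$. By Assumption 2, $\gp{h,(hz^{-1})^2}$ is finite in almost all the actions. As there are no involutions, it contains $z$, which is absurd.

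So $s_1=1$. Write $\sigma=[o,xo]$. The axis of $u_2=hxh^{-1}$ meets $L$ in $\sigma$, and its direction there is opposite to that of $x$. By (\ref{fold}) for $v=u_2$, the element $u_2x$ fixes $o$ and maps $\sigma$ to $x^{-1}\sigma$. The element $\gamma=h^{-1}x$ fixes $o$ and maps $x^{-1}\sigma$ to $\sigma$. Hence $\gamma u_2x=\gamma h^2\gamma^2$ fixes $\sigma$. By Assumption 2, $x=h\gamma$ has finite order in almost all the actions, a contradiction.
\end{proof}

We enlarge $\Lambda$ so that it exceeds $d_0$, the bound in Lemma \ref{short}, and the two absolute constants indicated in the proofs of Proposition \ref{gamma} and Proposition \ref{step}.

\section{The group $\Gamma$}\label{base}

For $m\geq8$ let
\[\Gamma_m=\gp{a,b,g_i\ (i\in\Z/m)\mid g_{i+1}=g_iag_i^{-1}}.\]
Make each $2$-cell of the presentation complex a hyperbolic quadrilateral with three equal $g$-sides, right angles at the ends of the $a$-side, and two angles $\pi/3$. Give $b$ length $1$. In the link, the end of each $g_i$ is joined to both ends of $a$ by edges of length $\pi/2$. The start of $g_i$ is joined to the start and to the end of $g_{i+1}$ by edges of length $\pi/3$. Every cycle has length at least $2\pi$. So the universal cover $X(m)$ is CAT$(-1)$ and $\Gamma_m$ is torsion-free \cite[II.5]{bh}.

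The shapes do not depend on $m$. Hence $X(m)$ is quasi-isometric to the Cayley graph uniformly in $m$, and nontrivial elements have translation length at least an absolute $\ell_0>0$. The Gauss--Bonnet formula gives a linear isoperimetric inequality independent of $m$.

In a CAT$(-1)$ space, isometries which move a long geodesic by at most $d_0$ agree near its middle with translations, with an error tending to zero as the length grows. Their commutators then move a point by less than $\ell_0$. So Assumption 1 holds for all $A$ above an absolute constant $A_0$. By (\ref{axis}), $d(o,ho)\leq d(o,h^2o)+O(1)$, so Assumption 2 holds vacuously.

Call a pair $(u,x)$ in $\Gamma_m$ \emph{trapped} if $\gp{u,x}$ is not cyclic and the pairs $(u_k,x)$ lie in finitely many conjugacy classes. An example is $(g_0,a)$.

\begin{proposition}\label{gamma}
For all large $m$ the following hold in $\Gamma_m$.
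\begin{itemize}
\item[1.] If $t\neq1$, $t'\in E(t)$ and $\gamma t\gamma^2t'=1$, then $\gamma\in E(t)$.
\item[2.] If $(u,x)$ is trapped, then $x$ is conjugate to $a$ and $u$ is not conjugate to $a^{-1}$.
\item[3.] $g_0\neq a$ and $\|g_0,a\|\leq\Lambda$.
\end{itemize}
\end{proposition}
\begin{proof}
Part 3 holds once $\Lambda$ exceeds the lengths of the edges. For the rest we consider counterexamples with $m\to\infty$. Let $I$ be the ultraproduct of the sets $\Z/m$, and let $\Gamma^*$ have the above presentation with $i\in I$. By the uniform isoperimetric inequality, $\Gamma^*$ is the subgroup of the ultraproduct of the $\Gamma_m$ formed by sequences of bounded word length. The map $i\mapsto i+1$ has no finite orbit on $I$. So finitely many of the defining relations always present a free group, and any finite system of equations which holds in $\Gamma^*$ lifts to a free group.

{\bf 1.} By Lemma \ref{short}, the counterexamples give elements of $\Gamma^*$ with $[t,t']=1$ and $\gamma t\gamma^2t'=1$. Lift them to a free group. There $\gamma^t$ solves the same equation as $\gamma$, so $\gamma^t=\gamma$ by Lemma \ref{algebra}. This is a contradiction.

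{\bf 2.} Suppose first that $x$ is not conjugate into $\gp a$. By Proposition \ref{growth}, $\|u_k,x\|\leq\Lambda$ for all $k\geq1$. By (\ref{axis}) we may conjugate so that, for an absolute $C$, the element $x$ has word length at most $C$ and every $u_k$ with $k\geq1$ has an $\gp x$-conjugate of length at most $C$. Let $U_m$ be the set of all these conjugates, and let $U\subseteq\Gamma^*$ be the ultraproduct of the $U_m$. For $v\in U_m$, some $(vxv^{-1})^{x^j}$ is in $U_m$, and Lemma \ref{margulis} bounds $j$ independently of $m$. So the same statement holds for $U$.

Write $\Gamma^*=H*_{\gp a}H'$, where $H$ is generated by $a$, $b$ and the $g_i$ in the finitely many orbits involved in $x$. In the Bass--Serre tree, $x$ fixes only the vertex $y$ of $H$. Hence $d(y,vxv^{-1}y)=2d(y,vy)$. As $d(y,vy)$ is bounded on $U$, we get $U\subseteq H$. An ultraproduct of finite sets is finite or uncountable, and $H$ is countable, so $U$ is finite. Thus some $v\in U$ satisfies $v_r=v^{x^j}$ with $r\geq1$. Lift this equation to a free group. By Lemma \ref{algebra}, $vx^{-1}$ lies in every term of the lower central series. So $v=x$, a contradiction.

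It remains to show that if $(u,x)$ is trapped and both elements are conjugate into $\gp a$, then every $u_k$ is conjugate to $a$. Indeed, this applies to $(u_1,x)$ in general, and to $(u,x)$ if $u$ is conjugate to $a^{-1}$.

Collapse the $a$-edges of $X(m)$. We get a simply connected triangle complex with vertex set $\Gamma_m/\gp a$. Apart from isolated points, its link has vertices $O_{i,j}$ and $I_{i,j}$, with $j\in\Z$, for the outgoing and incoming $g_i$-edges. The edges of the link are
\[I_{i,j}I_{i,j+1},\qquad O_{i,j}O_{i+1,j},\qquad O_{i,j}I_{i+1,j},\]
and $a$ shifts $j$ by one. The girth is at least $8$. So the complex is CAT$(-1)$ when the triangles are equilateral with angles $\pi/4$. Let $e$ be their side length, and give the $b$-edges this length too. Two vertices which are not adjacent are more than $e$ apart, because twice the altitude of a triangle exceeds $e$. A nontrivial power of $a$ turns each direction by at least $\pi/4$. For the direction of an edge, equality requires the power to be $a^{\pm1}$ and the edge to be an incoming $g_i$-edge.

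Let $x$ fix the vertex $y$, and let $u_k$ fix $y_k\neq y$. Then $y_{k+1}=u_ky$. For $r_k=d(y,y_k)\geq e$, comparison gives
\[\sinh(r_{k+1}/2)\geq\sin(\pi/8)\sinh r_k.\]
Hence $r_{k+1}\geq r_k$, strictly unless $r_k=e$ and the angle is $\pi/4$. Since the pair is trapped, for every $k$ there is a $g$-edge from $y$ to $y_k$, and $u_k$ is conjugate to $a^{\pm1}$. If the sign is negative, conjugate so that $u_k=a^{-1}$ and $y=g_i^{-1}\gp a$. The relation $a^{-1}g_i^{-1}g_{i+1}=g_i^{-1}$ gives an edge from $y_{k+1}$ to $y$. This is the wrong direction, a contradiction.
\end{proof}

We fix such an $m$ and write $\Gamma=\Gamma_m$.

\section{Subgroups $K_j$ and $P_j$}\label{trees}

For an infinite quasiconvex subgroup $P$, let $Y_P$ be the closed $100\delta$-neighbourhood of the union of the geodesics with both ends in the limit set of $P$. This set is strongly quasiconvex in the sense of \cite{c1}. The \emph{overlap} of two sets is the diameter of the intersection of their $5\delta$-neighbourhoods.

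Let $\rho\geq1$. In this section we consider actions which satisfy Assumption 1 and
\begin{equation}\label{powers}
d(y,g^jy)\leq d(y,gy)+3\rho\qquad\text{for all $g$ of finite order, $j\in\Z$ and $y\in X$.}
\end{equation}
For a natural number $D$ put $R=2^DD$. Let $x$ have order $p$, let $u$ be conjugate to $x$, and let $D\leq\|u,x\|\leq3D$. Put $K=\gp{x,u_D}$, and let $F$ be the largest finite subgroup normalised by $K$. We say that $P=FK$ is of \emph{tree type}.

\begin{proposition}\label{rigid}
If $D$ is large enough in terms of $c,A,\rho$, then the following hold for all $p>c$ and all subgroups $P,P'$ of tree type.
\begin{itemize}
\item[1.] $K=\gp x*\gp{u_D}$, and $P=F\rtimes K$ is quasiconvex. If the image of $w\in P$ in $K$ has cyclically reduced length $2k$, then $\ell(w)\geq kR$. The elements $x,u_{D-1},u_D$ normalise $F$ and induce the same automorphism of it.
\item[2.] If the overlap of $Y_P$ and $gY_P$ exceeds $4R$, then $g\in P$. If the overlap of $Y_P$ and $Y_{P'}$ exceeds $4R$, then one of $P,P'$ contains the other.
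\item[3.] If $t,t'\in P$, $t$ has infinite order, $\gamma t\gamma^2t'=1$ and $\|\gamma,t,t'\|\leq cR$, then $\gamma\in P$.
\end{itemize}
\end{proposition}

The proof occupies this section. Let $C(x)$ be the quasiconvex set of points moved by at most $d_0$ by all of $\gp x$. By (\ref{powers}), each nontrivial power of $x$ moves a point $y$ by $2d(y,C(x))+O(\rho)$. So the translates of a shortest segment from $C(x)$ to $C(u_k)$ meet with Gromov products $O(\rho)$. For large $D$, induction on $k$ shows that $\gp{x,u_k}=\gp x*\gp{u_k}$, that its Bass--Serre tree is quasi-isometrically embedded with edges of length $\|u_k,x\|+O(\rho)$, and that
\[\|u_{k+1},x\|=2\|u_k,x\|+O(\rho).\]
The largest finite subgroup normalised by $\gp{x,u_k}$ is the pointwise stabiliser of its limit set. This proves part 1 except for its last sentence.

Suppose that one of the remaining assertions fails for a sequence with $D\to\infty$. Take the limit tree at scale $R$. Put the base point in the overlap for part 2, at a point realising $\|\gamma,t,t'\|$ for part 3, and in $Y_P$ otherwise. In part 3 the axis of $t$, and hence $Y_P$, is at finite rescaled distance from it. After multiplying and conjugating by elements of $K$ and $K'$, all the data act on the limit tree.

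For $j\in\Z$ we now write $u_j$ for the sequence $(u_{D+j})$. Let $K_j$ consist of the sequences which act on the tree and have terms in $\gp{x,u_{D+j}}$. Define $F_j$ in the same way from the largest finite normalised subgroups, and put $P_j=F_jK_j$. Then $K_{j+1}\leq K_j$ and $F_j\leq F_{j+1}$.

Let $\sigma_j$ be the bridge from the fixed set of $x$ to that of $u_j$, oriented in this direction. Its length is $e_j=2^je_0$, where $1\leq e_0\leq3$, and
\begin{equation}\label{double}
\sigma_{j+1}=\sigma_j\cup u_j\sigma_j,\qquad x=u_j^{-1}u_{j+1}u_j.
\end{equation}
Both halves of $\sigma_{j+1}$ point towards its midpoint. The set $Y_j=K_j\sigma_j$ is a simplicial tree whose vertices are branch points. The group $K_j$ acts freely and transitively on its edges, and $F_j$ fixes it pointwise. The limit of the sets $Y_P$ is $Y_0$.

\begin{lemma}\label{fixer}
Let $\theta=2^{-2c-2}/(20c)$. If $f$ moves both ends of $\sigma_j$ by at most $\theta e_j$, then $f\in F_{j-1}$.
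\end{lemma}
\begin{proof}
Put $l=j-2c-2$. For $l\leq i\leq j$ define $\Omega_j=\{1\}$, $\Omega_i=\Omega_{i+1}\cup\Omega_{i+1}u_i$ and $V_i=\gp{f^w:w\in\Omega_i}$. Thus
\[V_i=\gp{V_{i+1},V_{i+1}^{u_i}}.\]
By (\ref{double}), $w\sigma_i\subseteq\sigma_j$ for $w\in\Omega_i$. So the generators of $V_l$ move $\sigma_l$ by at most $e_l/(20c)$. From now on we work in almost all the actions. By Lemma \ref{margulis}, $V_l$ is elementary. If $f$ had infinite order, then $u_{j-1}$ and $u_{j-2}$, and hence $x$, would lie in $E(f)$, which is impossible. So $V_l$ is finite.

Let $\varphi:V_l\to M$ be given by Assumption 1 for the subgroup $V_{l+2}$. Conjugation by $u_l$ on $V_{l+1}$ is realised by some $u'_l\in M$. The group $W=\gp{f^w:w\in\Omega_l,\ wx\in\Omega_l}$ contains $V_{i+2}^{u_i}$ for $l\leq i\leq j-2$, because $u_ix=u_{i+1}u_i$. In particular it contains a conjugate of $V_{l+2}$. So conjugation by $x$ on $W$ is realised by some $x'\in M$. Put $u'_{i+1}=u'_ix'u_i'^{-1}$. We claim that
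\[\varphi(s^{u_i})=\varphi(s)^{u'_i}\qquad(s\in V_{i+1}).\]
This follows by induction on $i$, since for $s\in V_{i+2}$ we have
\[\varphi(s^{u_{i+1}})^{u'_i}=\varphi(s^{u_{i+1}u_i})=\varphi(s^{u_ix})=\varphi(s)^{u'_ix'}.\]

By Lemma \ref{algebra}, $u'_i=x'$ for $i\geq l+c$. For such $i$, the group $\varphi(V_i)$ is therefore generated by the $\varphi(f)^{x'^k}$ with $0\leq k\leq j-i$. Take $i=l+c$. Lemma \ref{algebra} and injectivity on $V_{l+2}$ give $V_i=V_{i+1}=V_{i+2}$. This finite group is normalised by $u_i$ and $u_{i+1}$, and hence by $x$. So $f\in F_i\leq F_{j-1}$.
\end{proof}

Thus all the $F_j$ are equal to one group $F$, the pointwise stabiliser of any $\sigma_j$. By (\ref{aut}), $K_{-c-1}$ acts on $F$ through a group of class at most $c$. So $u_{-1}$ and $u_0$ act as $x$ does, and part 1 is proved.

In the next lemma, primes refer to a second pair $(u',x')$.

\begin{lemma}\label{arc}
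Suppose that $Y_0\cap Y'_0$ contains a nondegenerate arc. After shifting the primed indices, there are $l$ and $g\in P_l$ such that $g\sigma'_j=\sigma_j$ for $j\leq l$, and $gP'_jg^{-1}=P_j$ and $gY'_j=Y_j$ for all $j$.
\end{lemma}
\begin{proof}
The arc contains $w\sigma_k$ for some $k\leq0$ and $w\in K_k$. Fix $i\leq0$. For $j$ with $e_j\geq2e'_i$, let $Z_j$ be the set of cosets $hP'_i$ with $\sigma_j\subseteq hY'_i$. Each of them has a representative $h$ for which $h\sigma'_i$ lies in the initial part of $\sigma_j$ of length $2e'_i$. By Lemma \ref{fixer}, the coset is determined by the orientation of this edge and its position up to $\theta e'_i$. So $|Z_j|$ is bounded in terms of $c$.

By (\ref{double}), $Z_{j+1}\subseteq Z_j$ and $u_j^{-1}Z_{j+1}\subseteq Z_j$. If $i$ is sufficiently negative, then $Z_j=Z_{j+1}=Z_{j+2}$ for some $j\leq k$. Then $u_j$ and $u_{j+1}$ permute $Z_j$, and so does $x$. As $w^{-1}P'_i\in Z_j$, the tree $w^{-1}Y'_i$ contains the translates of $\sigma_j$ by the powers of $x$ and of $u_j$. So both ends of $\sigma_j$ are vertices of $w^{-1}Y'_i$.

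In particular $e_0/e'_0\in\Z[1/2]$. By symmetry this ratio is a power of $2$, and we shift the primed indices so that $e'_i=e_i$. Then $\sigma_i$ is an edge of $w^{-1}Y'_i$. Put $l=i-1$. The segment $\sigma_l$ runs from an end of this edge to its midpoint. So $\sigma_l=g\sigma'_l$ as oriented segments, where $g=w^{-1}w'$ with $w'\in K'_l$. Hence $g\sigma'_j=\sigma_j$ for all $j\leq l$.

By Lemma \ref{fixer} and (\ref{double}), $gF'g^{-1}=F$ and $gu'_jg^{-1}\in u_jF$ for $j<l$. So $gx'g^{-1}\in xF$, and the recursion gives $gu'_jg^{-1}\in u_jF$ for all $j$. This proves the assertions about $P_j$ and $Y_j$. Finally, $w^{-1}w'w=gw'g^{-1}\in P_l$ and $w\in P_l$, so $g\in P_l$.
\end{proof}

Apply the lemma to a conjugate of $(u,x)$ and use Lemma \ref{fixer}. We find that if $Y_0\cap\gamma Y_0$ contains a nondegenerate arc, then $\gamma\in P_l$ for some $l$.

\medskip
\noindent{\bf Proof of parts 2 and 3 of Proposition \ref{rigid}.}
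Suppose that $g\in P_j$ and that $Y_{j+1}\cap gY_{j+1}$ has diameter greater than $e_{j+1}$. Both trees are subcomplexes of $Y_j$. So they share the two edges at some vertex in the orbit of the end of $\sigma_j$. These edges are $w\sigma_j,wu_j\sigma_j$, and also $gw'\sigma_j,gw'u_j\sigma_j$, with $w,w'\in K_{j+1}$. Since $u_j^2\notin F$, we get $gw'\in wF$, so $g\in P_{j+1}$.

By induction, if $g$ lies in some $P_l$ and $Y_0\cap gY_0$ has diameter greater than $e_0$, then $g\in P_0$. This proves the first assertion of part 2. For the second, Lemma \ref{arc} gives $Y'_0=gY_s$ and $P'_0=gP_sg^{-1}$ with $g$ in some $P_l$. By symmetry we may assume $s\geq0$. Then $Y'_0\subseteq gY_0$, so $g\in P_0$ and $P'_0\leq P_0$.

In part 3, $t$ is hyperbolic on the tree. By Lemma \ref{three}, $Y_0\cap\gamma Y_0$ contains a nondegenerate arc, so $\gamma\in P_j$ for some $j$. We show that if $j<0$ then $\gamma\in P_{j+1}$. Work in almost all the actions and modulo $F$, that is, in $\gp x*\gp{u_j}$. The exponent sum of $u_j$ vanishes on $t$ and $t'$, and hence on $\gamma$, since $p\neq3$. So $\gamma$ lies in the free product of the $p$ conjugates of $\gp x$ by the powers of $u_j$. This group is residually a finite $p$-group, and it retracts onto $\gp{x,u_{j+1}}$. By Lemma \ref{algebra}, $\gamma$ equals its image under the retraction. By induction $\gamma\in P_0$.

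Each assertion thus holds in almost all the actions, contrary to the choice of the sequence. \qed

\section{Adding relations}\label{adding}

We recall the geometric small cancellation theorem. The cone of radius $\rho$ over $Y$ is $Y\times[0,\rho]$ with $Y\times\{0\}$ collapsed to an \emph{apex}. Its metric is given by
\[\cosh d((y,r),(y',r'))=\cosh r\cosh r'-\sinh r\sinh r'\cos\min\{\pi,d_Y(y,y')/\sinh\rho\},\]
where $d_Y$ is the length metric of $Y$. For a strongly quasiconvex subset of a $\delta'$-hyperbolic space, $d_Y\leq d+8\delta'$.

\begin{theorem}[{\cite{dg}, \cite[Sections 3, 5 and 6]{c1}; see also \cite{c2}}]\label{sc}
There are absolute positive constants $\delta_0,\delta_1,\Delta_0,\rho_0$ with the following property. Let $G$ act properly and cocompactly on a proper geodesic $\delta'$-hyperbolic space $Z$, where $\delta'\leq\delta_0$, and let $\rho\geq\rho_0$. Consider a $G$-invariant family, with finitely many orbits, of pairs $(N,Y)$, where $Y$ is closed and strongly quasiconvex and $N\trianglelefteq\mathrm{Stab}(Y)$ acts cocompactly on $Y$. Suppose that the $5\delta'$-neighbourhoods of the sets in distinct pairs intersect in diameter at most $\Delta_0$, and that nontrivial elements of each $N$ have translation length at least $10\pi\sinh\rho$.

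Let $\dot X$ be the length space obtained from $Z$ by attaching the cones of radius $\rho$ over the sets $Y$. Let $\mathcal N$ be generated by the groups $N$, and put $\bar G=G/\mathcal N$ and $\bar X=\dot X/\mathcal N$. Then:
\begin{itemize}
\item[1.] $\dot X$ and $\bar X$ are $\delta_1$-hyperbolic, $\bar X$ is proper and geodesic, and $\bar G$ acts on it properly and cocompactly.
\item[2.] The stabiliser in $\bar G$ of the apex over $Y$ is $\mathrm{Stab}(Y)/N$.
\item[3.] If $y\in\dot X$ is at least $\rho/2$ from all apices, then the ball of radius $\rho/20$ about $y$ maps isometrically onto the corresponding ball in $\bar X$. Nontrivial elements of $\mathcal N$ move $y$ by at least $\rho/5$.
\item[4.] If $y,y'\in Z$ are at distance $r<2\rho$ in $\dot X$, then $r\leq d_Z(y,y')\leq\pi\sinh(r/2)$.
\end{itemize}
\end{theorem}

We choose the parameters in the following order.
\begin{itemize}
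\item $\rho\geq\max(\rho_0,10^5\Lambda)$ is large compared with all absolute constants below.
\item $c\geq\max(10,100\pi\sinh\rho/\Delta_0)$ and $A=A_0+10c(\pi\sinh(2d_0)+1)+2d_0+1$.
\item $D\geq\Lambda$ satisfies Proposition \ref{rigid}. Put $R=2^DD$ and $\lambda=\Delta_0/(5R)$. We take $D$ so large that $\lambda\delta\leq\delta_0$, $\lambda(A+3\rho)\leq1$, $\lambda\leq\ell_0$ and $R\geq10c\rho+A$.
\item $q$ is an integer with $2^q>\pi\sinh(2\Lambda)/\lambda$. Let $n_0=2n_1+q+3+\nu$, where $\nu$ is the number of conjugacy classes of pairs in $\Gamma$ with $\|u,x\|\leq\Lambda$. Put $n_2=2n_0+2D$.
\item Finally, $p$ is any prime with $p>c$ and $p\lambda^2\geq10\pi\sinh\rho$.
\end{itemize}

Given $a\in G$, call a pair $(u,x)$ \emph{ordinary} in either of two cases: $u$ is conjugate to $a^{-1}$; or $x$ is not conjugate to $a$ and, if $x$ has finite order, $u$ is conjugate to $x$.

We say that $(G,X,a)$ satisfies {\bf Assumption 3} if Assumptions 1 and 2 and inequality (\ref{powers}) hold, together with the following.
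\begin{itemize}
\item[1.] $\|a\|\leq\Lambda$, and $a$ has finite order unless $G$ is torsion-free.
\item[2.] Every element $t$ of infinite order has $\ell(t)\geq\lambda$.
\item[3.] If $t$ has infinite order, $t'\in E(t)$ and $\gamma t\gamma^2t'=1$, then $\gamma\in E(t)$.
\item[4.] Let $(u,x)$ be ordinary and $\gp{u_{n_2},x}$ nonelementary. Then $(u_{2n_0},x)$ expands. If $x$ has infinite order, then $(u_{n_0},x)$ expands.
\end{itemize}

\begin{lemma}\label{start}
The triple $(\Gamma,X(m),a)$ satisfies Assumption 3.
\end{lemma}
\begin{proof}
Only condition 4 remains to be checked. By Proposition \ref{gamma} the pair is not trapped, so the pairs $(u_k,x)$ are pairwise nonconjugate. Hence $\|u_k,x\|>\Lambda$ for some $1\leq k\leq\nu+1$, and Proposition \ref{growth} applies.
\end{proof}

From now on let $(G,X,a)$ satisfy Assumption 3. A subgroup $E(t)$ with $0<\ell(t)\leq\Lambda$ is of \emph{cyclic type}. Let $\mathcal P$ consist of these subgroups and of the maximal subgroups of tree type. There are finitely many conjugacy classes of each type. The sets $Y_P$ form a locally finite family, so every subgroup of tree type lies in a maximal one. For $P\in\mathcal P$ put
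\[N_P=\gamma_{c+1}(P)P^p,\qquad\bar P=P/N_P.\]
Then $\bar P$ is a finite group in $\V$.

\begin{lemma}\label{peripheral}
\begin{itemize}
\item[1.] If $P=F\rtimes\gp t$ is of cyclic type, then $N_P=\gp{t^p}$.
\item[2.] If $P$ is of tree type, there is a retraction $\psi$ of $P$ onto the finite group $B=F\gp x$ which kills $N_P$. On each finite subgroup of $P$ it agrees with conjugation by an element of $G$.
\item[3.] If $w\in P$ has infinite order and $wN_P$ contains an element of finite order, then $\lambda\ell(w)\geq10\pi\sinh\rho$.
\end{itemize}
\end{lemma}
\begin{proof}
Part 1 follows from (\ref{aut}), and it gives part 3 for the cyclic type.

For the tree type, Proposition \ref{rigid} allows us to put $\psi(u_D)=x$. Since $B\in\V$, this map kills $N_P$. On $B'=F\gp{u_D}$ it is conjugation by $xu_{D-1}^{-1}$. Every finite subgroup of $P$ is conjugate in $P$ into $B$ or $B'$, so part 2 follows.

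Map $P$ to $\mathrm{SL}_2(\mathbb F_p[s]/(s^{c+1}))$ by killing $F$ and putting
\[x\mapsto\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad u_D\mapsto\begin{pmatrix}1&0\\s&1\end{pmatrix}.\]
The image is in $\V$, and elements of finite order in $P$ get trace $2$. Before reduction modulo $s^{c+1}$, a cyclically reduced word of length $2k$ has trace of degree exactly $2k$. So $2k>c$ for the element $w$ of part 3, and $\lambda\ell(w)\geq\lambda cR/2=c\Delta_0/10$.
\end{proof}

In particular every $N_P$ is torsion-free. By Proposition \ref{rigid}, $\mathrm{Stab}(Y_P)=P$ for the tree type, and this is clear for the cyclic type. Distinct members of $\mathcal P$ have overlap at most $5R$. For two of tree type this is Proposition \ref{rigid}, and for two of cyclic type it is Lemma \ref{margulis}. Suppose that $0<\ell(t)\leq\Lambda$ and that $Y_{E(t)}$ overlaps a set $Y_P$ of tree type by more than $5R$. Then $Y_P$ and $tY_P$ overlap by more than $4R$. So $t\in P$ and $\ell(t)\geq R$, a contradiction.

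Hence Theorem \ref{sc} applies to the rescaled space $Z=\lambda X$ and the pairs $(N_P,Y_P)$. We obtain $\dot X$, $\bar X$ and $\bar G$. Midpoints in $\dot X$ are taken up to an error of $1$.

Apices are at least $2\rho$ apart. So if a point lies further than $r$ from $Z$, or from its image in $\bar X$, then an element moving it by at most $2r$ fixes the nearest apex. Call a point \emph{thick} if it is at least $\rho/2$ from all apices. Part 3 of Theorem \ref{sc} gives the following rules.
\begin{itemize}
\item Let $y\in\dot X$ be thick, with image $\bar y$. An element of $\bar G$ moving $\bar y$ by less than $\rho/100$ has a unique preimage moving $y$ by less than $\rho/100$. We call it the \emph{lift} at $y$. The two displacements are equal.
\item Relations of length at most $10$ between such elements hold between their lifts.
\item If these hypotheses hold along a path in $\bar X$, then the lift is constant along the lifted path.
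\end{itemize}

\begin{lemma}\label{conj}
Let $\mathbf f,\mathbf f'$ be finite tuples in $G$, each of which moves some thick point of $\dot X$ by at most $\rho/1000$. Suppose that $\gp{\mathbf f}$ is finite or that $G$ is torsion-free. If the tuples are conjugate in $\bar G$, then they are conjugate in $G$.
\end{lemma}
\begin{proof}
We may assume that they have the same image. It moves every point of a geodesic between the two given points of $\bar X$ by at most $\rho/500$. Follow its lift along this geodesic. The lift is constant on thick parts, so consider a passage through the ball of radius $\rho/2$ about an apex. Lift the points of entry and exit to the same cone, over $Y_P$ say. The two lifted tuples $\mathbf f_1,\mathbf f_2$ lie in $P$ and agree in $\bar P$. By the formula for the cone metric, their entries, and the products of two entries of one tuple, satisfy $\lambda\ell<\pi\sinh\rho$.

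For the cyclic type this forces $\mathbf f_1=\mathbf f_2$. For the tree type $G$ has torsion, so $\gp{\mathbf f_1}$ is finite by induction along the geodesic. By Lemma \ref{peripheral}, the entries of $\mathbf f_2$ and their pairwise products have finite order. So $\gp{\mathbf f_2}$ fixes a point of the Bass--Serre tree of $P$ and is finite. Both tuples are then conjugate in $G$ to $\psi(\mathbf f_1)=\psi(\mathbf f_2)$.
\end{proof}

\begin{lemma}\label{root}
Let $g\in G$, $g^j\neq1$ and $y\in\dot X$. Suppose that $g$ has finite order or that $d(y,g^jy)=O(1)$. Then $d(y,gy)\leq d(y,g^jy)+O(1)$.
\end{lemma}
\begin{proof}
In the metric of $Z$ the inequality holds for all $g$, by (\ref{axis}), (\ref{powers}) and the bounds $\ell(g)\geq\lambda$ and $3\rho\lambda\leq1$. If $g$ has finite order, we may replace $y$ by the midpoint of $[y,g^jy]$. So assume $d(y,g^jy)=O(1)$.

If $y$ is within this distance of $Z$, use part 4 of Theorem \ref{sc}. Otherwise $y$ lies in the cone over some $Y_P$, and $g^j\in P$. Then $g\in P$: this is clear if $g$ has order $p$, and otherwise $Y_P$ and $gY_P$ share an axis. The angle at the apex between $y$ and $gy$ exceeds that between $y$ and $g^jy$ by at most $O(1)/\sinh\rho$. The claim follows from the formula for the cone metric.
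\end{proof}

\section{The quotient group}\label{quotient}

\begin{proposition}\label{step}
The triple $(\bar G,\bar X,\bar a)$ satisfies Assumption 3.
\end{proposition}
\begin{proof}
The map $X\to\bar X$ is $\lambda$-Lipschitz, and elements with $\ell\leq\Lambda$ acquire finite order. This gives condition 1. We check the other requirements in turn.

\medskip
{\bf Finite subgroups.} Finite subgroups of $G$ embed in $\bar G$ by Theorem \ref{sc}. Call their images \emph{old}, and call the other finite subgroups of $\bar G$ \emph{new}. A finite subgroup which moves a thick point by $O(1)$ lifts there, so it is old. Hence a new subgroup fixes an apex. It fixes only one, since otherwise it moves the geodesic between two apices by $O(1)$. In particular $\bar G$ has no involutions. An old subgroup of $\bar P$ moves a geodesic from the apex to the image of $Z$ by $O(1)$. Lifting at distance $\rho/2$ from the apex, we see that it is the image of a finite subgroup of $P$.

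We prove condition 1 of Assumption 1 for $F\leq V$. If $V$ is old, it follows from Lemma \ref{conj}. Otherwise we may assume $V=\bar P$. If $F'\leq\bar P$ is new and $F'^w\leq\bar P$, then $w$ fixes the apex, so $w\in\bar P$. Any homomorphism defined on $\bar P$ realises such conjugations. If $F$ is new, then so is every $F'$ in question, and we take $\varphi$ to be the identity. So let $F$ be old. Only old groups $F'$ need attention.

For the tree type, let $\varphi_0$ be given by Assumption 1 for $\psi(F)\leq B$ in $G$, and put $\varphi=\varphi_0\psi$. On every old subgroup of $\bar P$, the map $\psi$ is a conjugation. So $\varphi$ is injective on $F$. By Lemma \ref{conj}, $\psi(F')$ contains a $G$-conjugate of $\psi(F)$, and the map $\psi(s)\mapsto\psi(s^w)$ on $\psi(F')$ is a conjugation in $G$. Hence it is realised in $M$.

For the cyclic type $P=F_0\rtimes\gp t$, the old subgroups of $\bar P$ lie in $F_0$. Let $\varphi_0$ be given for $F\leq F_0$ in $G$. Conjugation by $t$ on $F_0$ is realised by some $t'\in M$, and $t'^p=1$. Extend $\varphi_0$ to $\bar P$ by $t\mapsto t'$, and apply Lemma \ref{conj}.

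\medskip
{\bf Condition 2 of Assumption 1.} Let $S$ move a geodesic of length $A$ by at most $d_0$. If the geodesic goes further than $d_0$ from the image of $Z$, then $S$ fixes an apex. Otherwise lift $S$ along it. We get two points of $Z$, at least $A-2d_0$ apart, which the lifted set moves by at most $\pi\sinh(2d_0)$ in $Z$. By Lemma \ref{margulis} in $X$ and the choice of $A$ and $\lambda$, the lifted set generates an elementary group. So does $S$.

\medskip
{\bf Translation lengths.} Suppose that $\bar t$ has infinite order and $\ell(\bar t)<\lambda$. The powers $\bar t^j$ with $1\leq j\leq\lceil1/\lambda\rceil$ move a point of the axis by $O(1)$. As $\bar t$ fixes no apex, this point is within $O(1)$ of the image of $Z$. The lifts are the powers of one element $t$, and they move a point of $Z$ by $O(1)$. So $\ell(t)=O(1)$ in $X$. We chose $\Lambda$ to exceed this absolute constant. Hence $\bar t$ has finite order, a contradiction.

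\medskip
{\bf Inequality (\ref{powers}).} Let $\bar g\neq1$ have finite order. Passing to a midpoint, we may assume that it moves $y$ by $O(1)$, and we must show that its powers move $y$ by at most $3\rho$. This is clear if $y$ lies in a cone whose apex is fixed by $\bar g$. Otherwise $y$ is within $O(1)$ of the image of $Z$. Let $g$ be the lift there. If $g$ has finite order, apply Lemma \ref{root}.

Let $g$ have infinite order. Join $y$ to a point moved by $O(1)$ by all of $\gp{\bar g}$. If this geodesic were thick, $g$ would have finite order. So it comes within $\rho/2$ of an apex, and $g$ lies in the corresponding group $P$. By (\ref{axis}), the lift of $y$ is within $O(1)$ of $Y_P$. So $y$ is within $\rho+O(1)$ of an apex fixed by $\bar g$, which suffices.

\medskip
{\bf Condition 3 of Assumption 3.} By Lemma \ref{short}, a counterexample $\bar\gamma,\bar t,\bar t'$ moves some point by at most $\Lambda$. This point is thick, and the lifts satisfy $\gamma t\gamma^2t'=1$. Carry $t$ and $t'$ along a geodesic to a point $z$ on the axis of $\bar t$. This geodesic is thick, because $\bar t$ fixes no apex. The commutators $[\bar t',_{j}\bar t]$ with $j\geq1$ lie in the torsion subgroup of $E(\bar t)$, so they move $z$ by $O(1)$. By (\ref{aut}) they vanish for $j=c+1$. Lifting them one at a time, we get $[t',_{c+1}t]=1$. Since $[w,t]\in E(t)$ implies $w\in E(t)$, we have $t'\in E(t)$. Hence $\gamma\in E(t)$ and $\bar\gamma\in E(\bar t)$.

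\medskip
{\bf Assumption 2.} Let $\bar h,o,r,\Sigma$ be as in its statement. Let $z$ be the midpoint of $[o,\bar ho]$, and let $z'$ be the midpoint of $[o,z]$. Away from its ends, $[o,\bar ho]$ is reflected by $\bar h$ up to $O(1)$. So $\bar h$ moves $z$ by $O(1)$ and $z'$ by $r/2+O(1)$, while $\bar h^2$ moves $[z',z]$ by $O(1)$.

If $[z',z]$ were thick, we could lift $\bar h$ at $z$ and carry its square to $z'$. Lemma \ref{root} would give $r=O(1)$, contrary to the choice of $\Lambda_0$. So this segment comes within $\rho/2$ of an apex. The apex is fixed by $\bar h^2$, and hence by $\bar h$. By (\ref{powers}) in $\bar X$, $r\leq4\rho$. So the elements of $\Sigma$ move $[o,\bar ho]$ by at most $\rho/1000$, and they fix the same apex. This proves condition 1.

Let $\bar\gamma$ be as in condition 2. If $o$ is further than $\rho/1000$ from the image of $Z$, then $\bar\gamma$ and $\bar h^2$ fix an apex, and we are done. Otherwise lift $\bar\gamma$, $\bar h^2$ and $(\bar\gamma\bar h^2\bar\gamma^2)^{-1}$ at $o$ to $\gamma,t,t'$. Then $\gamma t\gamma^2t'=1$, and $\|\gamma,t,t'\|\leq\pi\sinh\rho/\lambda\leq cR$ in $X$. Carry $t,t'$ along $[o,z]$ to the first point at distance $\rho/2$ from an apex. They lie in the corresponding group $P$.

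If $t$ had finite order, then $t^{(p+1)/2}$ would map to $\bar h$, and Lemma \ref{root} would give $r\leq10^{-4}r+O(1)$. So $t$ has infinite order. Now $\gamma\in P$, by Assumption 3 for the cyclic type and by Proposition \ref{rigid} for the tree type. Hence $\gp{\bar h,\bar\gamma}\leq\bar P$.

\medskip
{\bf Condition 4 of Assumption 3.} Proposition \ref{growth} now applies to $\bar X$. Let $(\bar u,\bar x)$ be a counterexample. Suppose that $\|\bar u_k,\bar x\|\leq\Lambda$ for $k$ in some subinterval of $[0,2n_0]$, and let $y_k$ realise these minima. The pair $(\bar u_{k+1},\bar x)$ moves $[y_k,y_{k+1}]$ by at most $3\Lambda+O(1)$. It fixes no apex, so this geodesic is thick. Likewise $y_k$ is within $\Lambda$ of the image of $Z$. Hence on this interval the pairs lift to pairs $(u_k,x)$ in $G$ with
\begin{equation}\label{bounded}
u_{k+1}=u_kxu_k^{-1},\qquad\|u_k,x\|\leq\pi\sinh(2\Lambda)/\lambda<2^q.
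\end{equation}
The group $\gp{u_{n_2},x}$ is nonelementary, because its image is.

Suppose that $\bar x$ has infinite order. By Proposition \ref{growth} we may use the interval $[1,n_0-n_1]$. We have $\ell(x)>\Lambda$, so $(u_{2+n_1},x)$ expands. This contradicts (\ref{bounded}) for $k=2+n_1+q$.

Suppose that $\bar x$ has finite order. Then so does $\bar u$, and we may use the interval $[0,2n_0]$. The lifted pair is ordinary. Indeed, if $\bar u$ is conjugate to $\bar a^{-1}$, then $u$ is conjugate to $a^{-1}$ by Lemma \ref{conj}. Otherwise $x$ is not conjugate to $a$, and if $x$ has finite order, then $u$ is conjugate to $x$ by the same lemma.

If $x$ has infinite order, then $(u_{n_0},x)$ expands, contrary to (\ref{bounded}) for $k=n_0+q$. So $x$ has order $p$. By (\ref{bounded}), $(u_1,x)$ does not expand, so $\|u_1,x\|\leq\Lambda\leq D$. On the other hand $(u_{2n_0},x)$ expands, and $\|u_{k+1},x\|\leq3\|u_k,x\|$ for all $k$. So $D\leq\|u_k,x\|\leq3D$ for some $1\leq k\leq2n_0+D$. Then $\gp{x,u_{k+D}}$ lies in a subgroup of tree type and has finite image in $\bar G$. Since $k+D\leq n_2$, this is a contradiction.
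\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Lemma \ref{start} and Proposition \ref{step} give triples $(G_i,X_i,a)$ satisfying Assumption 3, with $G_0=\Gamma$. They come with epimorphisms $G_i\to G_{i+1}$ and equivariant $\lambda$-Lipschitz maps $X_i\to X_{i+1}$. Let $G$ be the direct limit. Put $g=g_0^{-1}$ and $n=n_2+c+1$. The number $n$ does not depend on $p$.

For every finite $S\subseteq\Gamma$, the value of $\|S\|$ in $X_i$ tends to zero. So every element eventually has finite order, and $G$ has exponent dividing $p$. Each $N_P$ lies in $[P,P]P^p$. Hence the homomorphism $\Gamma\to(\Z/p)^2$ which sends $a$ and all $g_j$ to $(1,0)$, and $b$ to $(0,1)$, factors through $G$. This proves part 4.

The element $g_0a^{-1}$ moves a point of each $X_i$ by at most $2\Lambda<\rho/5$. By Theorem \ref{sc} it stays nontrivial, so $g_0\neq a$ in $G$. The Engel sequence of $(g_0,a)$ is the periodic sequence $(g_k)$. If it reaches $a$ in some group, then it is constant there, and $g_0=a$. By Lemma \ref{algebra}, this proves both assertions of part 2.

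Finally let $u,x\in\Gamma$. Suppose that $u=a^{-1}$, or that $u$ is conjugate to $x$ in $\Gamma$ and $x$ is not conjugate to $a$ in $G$. Then $(u,x)$ is ordinary in every $G_i$. For large $i$ the element $x$ has finite order and $\|u_{2n_0},x\|<1$, so $(u_{2n_0},x)$ does not expand. By Assumption 3, $\gp{u_{n_2},x}$ is elementary. It is generated by elements of finite order, so it is finite and has class at most $c$. Hence $u_{n_2+c}=x$ in $G$.

By Lemma \ref{algebra}, the case $u=a^{-1}$ gives $[a,_{n}x]=1$ for all $x$. The case $u=y^{-1}xy$ gives $[y,_{n}x]=1$ for all $y$, whenever $x$ is not conjugate to $a$. This proves parts 1 and 3. \qed

\begin{thebibliography}{99}
\bibitem{ab} A. Abdollahi, {\em Engel elements in groups}, in Groups St Andrews 2009 in Bath, Vol. 1, Cambridge University Press, 2011, 94--117; arXiv:1002.0309.
\bibitem{ak} A. Abdollahi, H. Khosravi, {\em When right $n$-Engel elements of a group form a subgroup?}, arXiv:0906.2439.
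\bibitem{baer} R. Baer, {\em Engelsche Elemente Noetherscher Gruppen}, Math. Ann. {\bf 133} (1957), 256--270.
\bibitem{bartholdi} L. Bartholdi, {\em Algorithmic decidability of Engel's property for automaton groups}, arXiv:1512.01717.
\bibitem{bludov} V. V. Bludov, {\em An example of not Engel group generated by Engel elements}, A Conference in Honor of Adalbert Bovdi's 70th Birthday, Debrecen, 2005.
\bibitem{bh} M. R. Bridson, A. Haefliger, Metric Spaces of Non-Positive Curvature, Springer, 1999.
\bibitem{c1} R. Coulon, {\em On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. {\bf 24} (2014), 251--345.
\bibitem{c2} R. Coulon, {\em Infinite periodic groups of even exponents}, arXiv:1810.08372.
\bibitem{delbee} C. d'Elb\'ee, {\em Lie methods for countably categorical Engel groups: the Wilson conjecture for 4-Engel 5-groups}, arXiv:2608.15664.
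\bibitem{dg} T. Delzant, M. Gromov, {\em Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. {\bf 1} (2008), 804--836.
\bibitem{dolbak} L. V. Dolbak, {\em The Engel length of the product of Engel elements}, Siberian Math. J. {\bf 47} (2006), 55--57.
\bibitem{gruenberg} K. W. Gruenberg, {\em The Engel elements of a soluble group}, Illinois J. Math. {\bf 3} (1959), 151--168.
\bibitem{hvl} G. Havas, M. R. Vaughan-Lee, {\em 4-Engel groups are locally nilpotent}, Internat. J. Algebra Comput. {\bf 15} (2005), 649--682.
\bibitem{heineken} H. Heineken, {\em Eine Bemerkung \"uber engelsche Elemente}, Arch. Math. {\bf 11} (1960), 321.
\bibitem{macdonald} I. D. Macdonald, {\em Some examples in the theory of groups}, in Mathematical Essays Dedicated to A. J. Macintyre, Ohio University Press, 1970, 263--269.
\bibitem{paulin} F. Paulin, {\em Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. {\bf 94} (1988), 53--80.
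\bibitem{smok} A. Smoktunowicz, {\em On Engel groups, nilpotent groups, rings, braces and the Yang-Baxter equation}, Trans. Amer. Math. Soc. {\bf 370} (2018), 6535--6564.
\bibitem{sozutov} A. I. Sozutov, {\em Two observations on groups with Engel elements}, Siberian Math. J. {\bf 60} (2019), 1099--1100.
\bibitem{wilson} J. S. Wilson, {\em Two-generator conditions for residually finite groups}, Bull. London Math. Soc. {\bf 23} (1991), 239--248.
\end{thebibliography}

\end{document}
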